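\documentclass[letterpaper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Gnd}{\mathcal{G}_{n,d}}
\newcommand{\Gnp}{\mathcal{G}(n,p)}
\newcommand{\Gnm}{\mathcal{G}(n,m)}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cN}{\mathcal{N}}

\title{Random regular graphs of high degree:\\ The threshold for two-point concentration of the chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that with high probability the chromatic number of the random regular graph $\Gnd$ takes one of two consecutive values whenever $d\le(2-\eps)n/\ln n$, and that the constant $2$ is best possible. Ben-Shimon and Krivelevich proved such concentration for $d=o(n^{1/5})$. For $d\ge n^{\eps}$ we also identify the two values. The same threshold holds for the binomial random graph $\Gnp$, where two-point concentration was known for $p\le n^{-1/2-\eps}$. The main tools are a switching estimate for the probability that $\Gnd$ avoids a given large graph, and an asymptotically exact second moment computation.
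\end{abstract}

\section{Introduction}
The random regular graph $\Gnd$, where $dn$ is even, is chosen uniformly from the $d$-regular graphs on $[n]=\{1,\ldots,n\}$. It is usually compared with the binomial random graph $\Gnp$, whose edges appear independently with probability $p$, and with the uniformly random graph $\Gnm$ with $m$ edges (see \cite{JLR}). An event holds \emph{with high probability} (w.h.p.) if its probability tends to one as $n\to\infty$.

We identify a graph with its edge set, so $|X|$ is the number of edges of $X$. We write $\Gamma_G(v)$ for the neighborhood of $v$ in $G$, put $\Gamma_G[v]=\Gamma_G(v)\cup\{v\}$, and denote falling factorials by $(x)_r$. The notation $\tO(f)$ means $O(f\ln^Cn)$ for some constant $C$.

The asymptotic value of the chromatic number $\chi(\Gnd)$ was found in \cite{FL,KSVW,CFRR}. Our subject is the width of its distribution. For $\Gnp$, following Shamir and Spencer \cite{SS} and {\L}uczak \cite{Luc}, Alon and Krivelevich \cite{AK} proved concentration on two consecutive values for $p\le n^{-1/2-\eps}$. Achlioptas and Naor \cite{AN} located the two values for constant $np$, and Coja-Oghlan, Panagiotou and Steger \cite{CPS} gave three explicit values for $p\le n^{-3/4-\eps}$. For $n^{-1/2+\eps}\le p=o(1)$, Surya and Warnke \cite{SW} obtained an interval of length about $\sqrt n\,p/\ln n$ and asked whether this is close to optimal. For constant $p$, Heckel \cite{Hec21} and Heckel and Riordan \cite{HR} showed that two-point concentration fails.

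For $\Gnd$ with constant $d$, the chromatic number is known to within one, and exactly for most large $d$ \cite{AM,KPW,CEH}. For growing $d$, the best result we know of is the following.

\begin{thm}[Ben-Shimon and Krivelevich \cite{BK}]\label{t:BK}
If $d=o(n^{1/5})$, then there is an integer $t=t(n,d)$ such that w.h.p.\ $\chi(\Gnd)\in\{t,t+1\}$.
\end{thm}

Its authors asked whether the range extends to $d\le n^{1/2-\eps}$, to match \cite{AK}. We show that it extends much further, and we find where it ends.

\begin{thm}\label{t:main}
For every constant $\eps>0$ and every $d\le(2-\eps)n/\ln n$ there is an integer $t=t(n,d)$ such that w.h.p.\ $\chi(\Gnd)\in\{t,t+1\}$.
\end{thm}

\begin{thm}\label{t:sharp}
For every constant $c>2$ there is a sequence of pairs $(n,d)$, with $n\to\infty$ and $d=(c+o(1))n/\ln n$, for which no interval of length $\ln n$ contains $\chi(\Gnd)$ with probability at least $2/3$.
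\end{thm}

The two values are given by the first moment in $\Gnm$. Put $m=dn/2$, and let $E_k$ be the expected number of proper colorings of $\Gnm$ with colors from $[k]$, divided by $k!$.

\begin{thm}\label{t:loc}
Let $\eps>0$ be constant and $n^\eps\le d\le(2-\eps)n/\ln n$. Let $t$ be the least $k\ge2$ with $E_k\ge e^{-n/k}$. Then w.h.p.\ $\chi(\Gnd)\in\{t,t+1\}$. Moreover, there is $C=C(\eps)$ such that w.h.p.\ $\chi(\Gnd)=t$ if $E_t\ge e^{Cn/t}$.
\end{thm}

The proofs also apply to the binomial model, and so answer the question of \cite{SW} in the negative.

\begin{thm}\label{t:gnp}
For every constant $\eps>0$ and every $p\le(2-\eps)/\ln n$, w.h.p.\ $\chi(\Gnp)$ takes one of two consecutive values. For every constant $c>2$ this fails along some sequence with $p=(c+o(1))/\ln n$.
\end{thm}

The constant $2$ has a simple heuristic explanation. In a typical near-optimal coloring, the class sizes are roughly Gaussian with variance $1/p$. The largest class therefore exceeds the average by about $\sqrt{2\ln n/p}$, while the independence number exceeds it by about $2/p$. Once $p>2/\ln n$, colorings make use of the largest independent sets, whose number fluctuates.

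Our second moment argument descends from those of Achlioptas and Naor \cite{AN}, Heckel \cite{Hec18}, and Heckel and Panagiotou \cite{HP}. The last of these is the closest: it proves two-point concentration for a restricted chromatic number of dense $\Gnm$. As there, we fix the class sizes and sort pairs of colorings by their overlap. The proof of Lemma \ref{l:edge} adapts the degree switching recursion of Liebenau and Wormald \cite{LW}. Estimates related to Lemma \ref{l:avoid} were obtained analytically by McKay \cite{McK} and by Isaev and McKay \cite{IM}. The proof of Theorem \ref{t:sharp} uses the planting and chaining strategy of \cite{Hec21,HR}, with a further coupling that restores regularity.

Section \ref{s:prelim} fixes notation and collects tools. Section \ref{s:struct} estimates the probability that $\Gnd$ avoids a given graph. Theorems \ref{t:main} and \ref{t:loc} are proved in Section \ref{s:main}, and Theorem \ref{t:sharp} in Section \ref{s:sharp}. Each of these two sections ends with the corresponding half of Theorem \ref{t:gnp}.

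\section{Preliminaries}\label{s:prelim}
\subsection{Conventions and standard estimates}
Unless stated otherwise, $n$ is large and $n^\eps\le d\le Kn/\ln n$, where $0<\eps<1$ and $K\ge2$ are constants on which implicit constants may depend. Put
\[
N=\binom n2,\qquad m=\frac{dn}2,\qquad p=\frac mN,\qquad \lambda=-\ln(1-p),\qquad\theta=\frac p{1-p}=e^\lambda-1 .
\]
The probability that $\Gnm$ avoids $x$ given pairs is $e^{\phi(x)}$, where $\phi(x)=\sum_{i=0}^{m-1}\ln(1-\frac x{N-i})$ for $x\le N-m$ and $\phi(x)=-\infty$ for larger $x$. As a function of a real variable, $\phi$ is concave, and
\begin{equation}\label{e:phi}
\phi'(x)\le-\lambda\quad(1\le x<N-m),\qquad \phi'(x)=-\lambda\left(1+O\left(\tfrac{x+1}N\right)\right)\quad(0\le x\le 2N/3).
\end{equation}

We use two standard tail bounds \cite{JLR,McD}. A binomial or hypergeometric variable with mean $\mu$ deviates from $\mu$ by $u$ or more with probability at most $2e^{-u^2/(2\mu+u)}$ (Chernoff). For a function of a random permutation of $[n]$ that changes by at most $c$ under a transposition, the corresponding bound is $2e^{-u^2/(2c^2n)}$ (Azuma).

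\subsection{Graphs with given degrees}
\begin{lem}\label{l:factor}
Let $H$ be a graph on $[n]$ with minimum degree $n-o(n)$, and let $1\le D=o(n)$. Every sequence of integers $f_v\in[D,3D]$ with even sum is the degree sequence of a spanning subgraph of $H$.
\end{lem}
\begin{proof}
Take a largest $F\subseteq H$ with degrees at most $f_v$, and suppose that some vertex is deficient. Choose two deficient vertices $u,v$, or $u=v$ if it is the only one, in which case it lacks at least two edges. Distinct deficient vertices are not joined in $H\setminus F$. So there are $o(n)$ of them, and $|F|\ge Dn/3$. All but $o(Dn)$ edges $xy\in F$ satisfy $ux,vy\in H\setminus F$. Replacing $xy$ by $ux,vy$ enlarges $F$, a contradiction.
\end{proof}

The following special case of a known formula is needed only in Section \ref{s:sharp}.

\begin{thm}[McKay and Wormald \cite{MW}]\label{t:MW}
Let $c>2/3$ be constant. Let $(d_v)_{v\in[n]}$ have even sum and average $\bar d$, where $cn/\ln n\le\bar d\le n/2$ and $d_v=\bar d+\tO(1)$ for all $v$. With $\mu=\bar d/(n-1)$, the number of graphs with these degrees is
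\[
(1+o(1))\sqrt2\,e^{1/4}\left(\mu^\mu(1-\mu)^{1-\mu}\right)^N\prod_v\binom{n-1}{d_v}.
\]
\end{thm}

\section{Some structural properties of $\Gnd$}\label{s:struct}
Throughout this section, $X$ is a graph on $[n]$ with maximum degree $\tO(n/d)$. Let $x_v$ be its degrees and $\bar x$ their average, and put
\[
\hat x_v=x_v-\bar x,\qquad Q(X)=\sum_v\hat x_v^2,\qquad D=1+\max_vx_v-\min_vx_v,\qquad\rho(X)=\Pr[\Gnd\cap X=\emptyset].
\]
Note that $pD=\tO(1)$.

\subsection{Edge probabilities}
\begin{lem}\label{l:edge}
For every pair $av\notin X$,
\[
\Pr[av\in\Gnd\mid\Gnd\cap X=\emptyset]=\frac m{N-|X|}+\frac{p(\hat x_a+\hat x_v)}n+\tO\left(\frac D{n^2}\right)=p+\tO\left(\frac1n\right).
\]
\end{lem}
\begin{proof}
For $r\le30\ln n$, an \emph{instance of order $r$} is a pair $(H,\bd)$ in which $H$ is obtained from $K_n\setminus X$ by deleting at most $r$ edges, all $d_v\le d$, and $\sum_v(d-d_v)\le r$. All estimates below are uniform over instances. Let $h_v$ be the degrees of $H$, let $\be_v$ be the $v$th unit vector, and let $\cN(H,\bd)$ count the spanning subgraphs of $H$ with degree sequence $\bd$.

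If $\bd$ has even sum, such subgraphs exist by Lemma \ref{l:factor}. Let $G$ be a uniformly random one, and put $P(av)=P_{H,\bd}(av)=\Pr[av\in G]$. Conditioning on $av\in G$ and deleting this edge gives the instance $(H-av,\bd-\be_a-\be_v)$. We have $P(av)\le2p$, because the switch $av,xy\to ax,vy$ can be performed in $(1-o(1))dn$ ways and reversed in at most $d^2$ ways.

Put $y_v=d_v/h_v$ and $\bar y=m/(N-|X|)=d/(n-1-\bar x)$. Expanding $1/h_v$ to second order and using $\sum_v\hat x_v=0$, we get
\begin{equation}\label{e:y}
y_v-\bar y=\tO\left(\frac{pD+d-d_v}n\right)=\tO\left(\frac1n\right),\qquad\sum_{v\in S}(y_v-\bar y)=\tO\left(\frac Dn\right)\quad\text{if }|S|=n-\tO\left(\frac nd\right).
\end{equation}

Now let $\bd$ have odd sum, let $a\ne b$, and put $U=\Gamma_H(a)\cap\Gamma_H(b)$. Counting in two ways the replacements of an edge $av$ by a non-edge $bv$, with $v\in U$, gives
\begin{equation}\label{e:S}
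\frac{\cN(H,\bd-\be_a)}{\cN(H,\bd-\be_b)}=\frac{S_{ab}}{S_{ba}},\qquad S_{ab}=\sum_{v\in U}P_{H,\bd-\be_b}(av)\left(1-P_{H-av,\,\bd-\be_a-\be_b-\be_v}(bv)\right).
\end{equation}
Let $\eta_r$ be the least number such that, in all instances of order $r$ with odd sum and for all $a\neq b$, this ratio is within a factor $e^{\eta_r}$ of
\begin{equation}\label{e:cand}
\frac{d_a(h_b-d_b+1)}{d_b(h_a-d_a+1)}.
\end{equation}
Since edge probabilities are at most $2p$, we have $S_{ab}=(1+o(1))d$, so $\eta_r=o(1)$. We improve this bound in two steps.

\emph{Step 1: from ratios to edge probabilities.} Take an instance of order $r$ with even sum, and distinct $v,w\in\Gamma_H(a)$. The definition of $\eta_{r+2}$, applied to $(H-av-aw,\bd-\be_a)$, gives
\[
\frac{\Pr[av\in G,\ aw\notin G]}{\Pr[aw\in G,\ av\notin G]}=\frac{y_v(1-y_w)}{y_w(1-y_v)}e^{O(\eta_{r+2})}.
\]
Therefore
\begin{equation}\label{e:diff}
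P(av)-P(aw)=\Pr[aw\in G,\ av\notin G]\left(\frac{y_v-y_w}{y_w(1-y_v)}+O(\eta_{r+2})\right).
\end{equation}
The average of $P(aw)$ over $w\in\Gamma_H(a)$ is exactly $y_a$. Averaging \eqref{e:diff} thus gives $P(av)=p(1+O(\eta_{r+2})+\tO(1/d))$. Applying this estimate also after conditioning on $aw\in G$, we see that the probability on the right of \eqref{e:diff} is $p(1-p)(1+O(\eta_{r+4})+\tO(1/d))$. Hence
\[
P(av)-P(aw)=(y_v-y_w)(1+\tO(1/d))+O(p\eta_{r+4}).
\]
Averaging once more and using \eqref{e:y},
\begin{equation}\label{e:P}
P(av)=y_a+y_v-\bar y+O(p\eta_{r+4})+\tO\left(\frac D{n^2}+\frac{d-d_v}{dn}\right).
\end{equation}

\emph{Step 2: from edge probabilities to ratios.} Take an instance of order $r$ with odd sum. Write $\eta=\eta_{r+7}$, and write $S_{ab}=\sum_{v\in U}u_v(1-u_v')$ as in \eqref{e:S}. By \eqref{e:y} and \eqref{e:P},
\[
u_v-y_a=O(p\eta)+\tO\left(\frac{pD+d-d_v+\mathbf 1_{v=b}}n\right)\qquad(v\in\Gamma_H(a)).
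\]
These differences sum to zero, and $|\Gamma_H(a)\setminus U|=\tO(n/d)$. So
\[
\sum_{v\in U}(u_v-y_a)=\tO(\eta+D/n),\qquad\sum_{v\in U}|u_v-y_a|=\tO(d\eta+D).
\]
Next, \eqref{e:P} gives $u'_v=z_b+\zeta_v+O(p\eta)+\tO(D/(dn))$, where
\[
z_b=\frac{d_b-1}{h_b},\qquad\zeta_v=\frac{d_v-1}{h_v-1}-\bar y=\tO(1/n).
\]
Let $\zeta$ be the average of $\zeta_v$ over $U$. Combining these estimates,
\[
S_{ab}=|U|\,y_a(1-z_b-\zeta)\left(1+O(p\eta)+\tO\left(\frac\eta d+\frac D{dn}\right)\right).
\]
The same holds with $a$ and $b$ exchanged, with the same $U$ and $\zeta$. Both $\zeta$ and $z_a-z_b$ are $\tO(1/n)$, so dropping $\zeta$ changes $S_{ab}/S_{ba}$ by a factor $1+\tO(n^{-2})$. Finally, $y_a(1-z_b)/(y_b(1-z_a))$ equals \eqref{e:cand}. We conclude that
\[
\eta_r\le\eta_{r+7}/e+\tO(D/(dn)).
\]
After $\lceil3\ln n\rceil$ iterations we obtain $\eta_4=\tO(D/(dn))$. The lemma now follows from \eqref{e:P} with $r=0$, where $y_v=\bar y+p\hat x_v/n+\tO(D/n^2)$.
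\end{proof}

\subsection{Avoiding a given graph}
\begin{lem}\label{l:avoid}
$\displaystyle\ln\rho(X)=\phi(|X|)+\frac\theta n\left(|X|-\frac{Q(X)}2\right)+\tO\left(\frac1d+\frac{D^2}n\right)$.
\end{lem}
\begin{proof}
Let $f(X)$ be the error term, so that $f(\emptyset)=0$. Add an edge $av$ to $X$. Then $\phi(|X|)$ changes by $\ln(1-m/(N-|X|))$, and $|X|-Q(X)/2$ changes by $2/n-\hat x_a-\hat x_v$. By Lemma \ref{l:edge}, $\ln\rho(X)$ changes by
\[
\ln\left(1-\frac m{N-|X|}\right)-\frac{\theta(\hat x_a+\hat x_v)}n+\tO\left(\frac D{n^2}\right).
\]
So $f$ changes by $\tO(D/n^2)$.

By Lemma \ref{l:factor}, $X$ lies in a graph $X'$ whose degrees all equal $\max_vx_v+D$, except that one may be larger by one. By Vizing's theorem, $X'$ splits into matchings so that each vertex is missed by at most two of them. If we build $X'$ one matching after another, the degrees always differ by $O(1)$. Hence $f(X')=\tO(|X'|/n^2)=\tO(1/d)$. Now delete the $O(nD)$ edges of $X'\setminus X$. Throughout this process the degrees differ by $O(D)$, so $f$ changes by $\tO(D^2/n)$ in total.
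\end{proof}

\begin{cor}\label{c:first}
W.h.p.\ every independent set of $\Gnd$ has fewer than $\Delta=\lceil3\ln n/\lambda\rceil$ vertices. For every $k\le n$,
\[
\Pr[\chi(\Gnd)\le k]\le E_k\exp\left(O(\ln n)+\tO(n/d^2)\right)+o(1).
\]
\end{cor}
\begin{proof}
By Lemma \ref{l:edge}, a given $\Delta$-set is independent with probability at most $n^{-1.4\Delta}$, which gives the first claim. A $k$-colorable graph has at least $k!$ proper colorings from $[k]$. If all classes of a map $[n]\to[k]$ have size less than $\Delta$, apply Lemma \ref{l:avoid} to its graph $X$ of monochromatic pairs. Here $\theta|X|/n=O(\ln n)$ and $D\le\Delta$, so the second claim follows from Markov's inequality.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:loc}}\label{s:main}
\subsection{The expected number of colorings}
For $2\le k\le n/2$ put $s=n/k$ and $A_0=n(s-1)/2$. A map $\sigma:[n]\to[k]$ with class sizes $s_1,\ldots,s_k$ has
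\[
A(\sigma)=\sum_i\binom{s_i}2=A_0+\frac12\sum_i(s_i-s)^2
\]
monochromatic pairs, and $E_k=\frac1{k!}\sum_\sigma e^{\phi(A(\sigma))}$. Define
\[
\Psi(n,k)=\ln\left(\frac1{k!}\sum_\sigma e^{-\lambda A(\sigma)}\right),\qquad\Phi(k)=\Psi(n,k)+\phi(A_0)+\lambda A_0 .
\]
By \eqref{e:phi}, $\ln E_k\le\Phi(k)$. At least $k^n(n+1)^{-k}$ maps have class sizes differing by at most one. Hence, for $k\le d/\ln d+3$, both $\ln E_k$ and $\Phi(k)$ equal
\begin{equation}\label{e:crude}
n\ln k+\phi(A_0)+O(k\ln n).
\end{equation}
Thus $\ln E_k$, $\Phi(k)$ and $\Psi(n,k)$ are all less than $-n$ for $k\le d/(3\ln d)+1$. For $d/(3\ln d)\le k\le d/\ln d+3$ they all equal $n(\ln k-\lambda s/2+o(1))$. This is positive for $k\ge d/\ln d$, and it changes by $o(n)$ when $k$ changes by one.

Call $k=k(n)$ \emph{critical} if $k=\Theta(d/\ln n)$ and $\lambda s=2\ln k+o(1)$. We have shown that $t-1$, $t$ and $t+1$ are critical, for $t$ as in Theorem \ref{t:loc}. For critical $k$ we have $s=\Theta(\ln n/\lambda)=\Omega(\ln^2n)$ and $\tO(1/k)=o(1)$.

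Let $\nu=\nu_{n,k}$ be the distribution on maps $\sigma$ that is proportional to $e^{-\lambda A(\sigma)}$. Put $\pi_u=\nu(s_1=u)$ and $\mu_u(n)=\binom nue^{-\lambda\binom u2}$.

\begin{lem}\label{l:sizes}
For all $\lambda>0$ and $k\ge3$ the following hold.

{\rm(a)} $k\pi_ue^{\Psi(n,k)}=\mu_u(n)e^{\Psi(n-u,k-1)}$.

{\rm(b)} With $s'=(n-u)/(k-1)$,
\[
\frac{\pi_{u+1}}{\pi_u}=\E_\nu\left[\frac{s_2}{u+1}e^{\lambda(s_2-1-u)}\Bigm|s_1=u\right]\ge\frac{s'}{u+1}e^{\lambda(s'-1-u)}.
\]

{\rm(c)} $\pi_u$ is largest at $\lfloor s\rfloor$ or $\lceil s\rceil$, and $\pi_u\le\exp(-\lambda(|u-s|-2)^2/2)$ for $|u-s|\ge2$.
\end{lem}
\begin{proof}
For (a), choose the first class and then color the remaining vertices. A vector of class sizes has weight proportional to $\prod_ie^{-\lambda\binom{s_i}2}/s_i!$. Moving one unit from $s_2$ to $s_1$ gives the identity in (b), and the inequality is Jensen's. In particular, $\pi_{u+1}/\pi_u\ge e^{\lambda(s-1-u)}$ for $u\le s-1$. Moving one unit in the other direction and using the convexity of $e^{-\lambda x}/(x+1)$ gives $\pi_u/\pi_{u+1}\ge e^{\lambda(u-s)}$ for $u\ge s$. Multiplying these ratios gives (c).
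\end{proof}

Take $u=0$ in (a) and (c), and note that $\phi(x)+\lambda x$ is non-increasing for $x\ge1$. For critical $k$ we obtain
\begin{equation}\label{e:jump}
\Phi(k)-\Phi(k-1)\ge-\ln(k\pi_0)\ge(1-o(1))s\ln k .
\end{equation}

\begin{defn}
Let $k$ be critical. A vector $(s_1,\ldots,s_k)$ of class sizes with sum $n$ is \emph{admissible} if, for some constant $\gamma>0$ and some $1\le\delta\le k^{0.9}$,
\[
\max_i|s_i-s|\le\delta,\qquad\delta=O(\sqrt s),\qquad\lambda\delta\le2-\gamma,\qquad\sum_i|s_i-s|=o(k/\lambda).
\]
We write $A=\sum_i\binom{s_i}2$, and we let $M$ be $e^{\phi(A)}$ times the number of unordered partitions of $[n]$ with these class sizes.
\end{defn}

\begin{lem}\label{l:profile}
Let $k$ be critical.

{\rm(a)} If $d\le(2-\eps)n/\ln n$, some admissible vector has $\ln M\ge\Phi(k)-O(s)$.

{\rm(b)} If $d=\Theta(n/\ln n)$, some admissible vector has $\ln M\ge\Phi(k)-n^{1-1/(4K)}$.
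\end{lem}
\begin{proof}
An admissible vector has $A-A_0=O(n)$. By \eqref{e:phi}, $\phi(A)=\phi(A_0)-\lambda(A-A_0)+O(\ln n)$, and so
\[
\ln M=\Phi(k)+\ln\nu(\text{the class sizes are a permutation of this vector})+O(\ln n).
\]
Up to permutation there are at most $(k+1)^{2\delta+1}=e^{O(s)}$ admissible vectors for a given $\delta$. It therefore suffices to bound the probability of admissibility from below. Lemma \ref{l:sizes}(c) gives $\E_\nu|s_1-s|\le\lambda^{-2/3}+o(1)$, so with $\nu$-probability $1-o(1)$ we have
\begin{equation}\label{e:l1}
\sum_i|s_i-s|\le k\lambda^{-3/4}.
\end{equation}

(a) If $k\le n^{2/5}$, take $\delta=1$. A vector whose entries differ by at most one has the largest weight, so its probability is at least $(n+1)^{-k}=e^{-o(s)}$. If $k>n^{2/5}$, take $\delta=\sqrt{(2+\eps)\ln n/\lambda}$. Then $\delta=O(\sqrt s)$, $\delta\le k^{0.9}$ and $\lambda\delta\le\sqrt{4-\eps^2}+o(1)$. By Lemma \ref{l:sizes}(c), some $|s_i-s|$ exceeds $\delta$ with probability $O(k\lambda^{-1/2}n^{-1-\eps/2})=o(1)$.

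(b) Take $\delta=1/\lambda$ and $T=n^{1-1/(3K)}$. By Lemma \ref{l:sizes}(c), the deviations $|s_i-s|$ that exceed $\delta$ have expected sum at most $n^{1-1/(2K)+o(1)}$. So with probability at least $1/2$ their sum is at most $T$ and \eqref{e:l1} holds. Reset these entries to $\lfloor s\rfloor$. Restore the total by changing, by one each, at most $2T$ other entries that lie within $\delta/2$ of $s$. The result is admissible. Only entries below $2s$ were increased, so each unit change multiplies the weight by at least $n^{-O(1)}$. Each result arises from at most $(2k+1)^{4T}$ vectors. Hence the probability of admissibility is at least $n^{-O(T)}$.
\end{proof}

\subsection{The second moment}
\begin{prop}\label{p:second}
There is a constant $C_0$, depending only on $\eps$, $K$ and the constants in the definition of admissibility, such that if an admissible vector has $M\ge e^{C_0s}$, then w.h.p.\ $\chi(\Gnd)\le k$.
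\end{prop}

Fix such a vector, and note that $s_i=(1+o(1))s$ uniformly in $i$. Let $Z$ count the unordered partitions of $\Gnd$ into independent sets of these sizes. Fix a partition $V_1,\ldots,V_k$ of $[n]$ with $|V_i|=s_i$, and call its parts \emph{rows}. Let $\tau:[n]\to[k]$ be uniformly random subject to $|\tau^{-1}(j)|=s_j$ for all $j$. Let $X$ be the graph of pairs lying in a common row, and $Y$ the graph of pairs that are monochromatic under $\tau$. Since $\theta Q(X)/n=O(\theta\delta^2)=O(\ln n)$, Lemma \ref{l:avoid} gives $\E Z\ge Mn^{-O(1)}$. By symmetry,
\[
\frac{\E Z^2}{(\E Z)^2}=\E R,\qquad\text{where}\quad R=\frac{\rho(X\cup Y)}{\rho(X)^2}.
\]
By Chebyshev's inequality it suffices to show that $\E R\le1+o(1)$.

The \emph{cells} are the sets $V_i\cap\tau^{-1}(j)$, of sizes $r_{ij}$. Put
\[
W=|X\cap Y|=\sum_{i,j}\binom{r_{ij}}2,\qquad\alpha=A/N,\qquad w=\alpha A=O(s^2).
\]
A cell is \emph{large} if $r_{ij}>2s/3$. Each row and each color has at most one large cell. Call $\tau$ \emph{close} if it has at least $(1-\beta)k$ large cells, and \emph{far} otherwise. The constant $\beta$ comes from the next lemma.

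\begin{lem}\label{l:close}
For a sufficiently small constant $\beta>0$, we have $\E[R\,\mathbf 1_{\rm close}]\le e^{O(s)}/\E Z$.
\end{lem}
\begin{proof}
We must show that $\sum\rho(X\cup Y)/\rho(X)\le e^{O(s)}$, where the sum is over close unordered partitions. By Lemma \ref{l:edge}, each term is at most $e^{-\lambda_1(A-W)}$, where $\lambda_1=\lambda-\tO(1/n)\le\lambda$. Here $A-W$ counts the pairs that lie in a common row and receive different colors.

Fix the set $I$ of rows without a large cell, so $|I|\le\beta k$. Rename the colors so that, for $i\notin I$, the large cell of row $i$ has color $i$; the remaining colors get the names in $I$. Let $\ell$ count the vertices with row in $I$ and color outside $I$. Let $\ell'$ count those with row outside $I$ and color in $I$. All rows and classes have size within $\delta$ of $s$, so $\ell-\ell'\le2\delta|I|$. We may therefore multiply each term by $\beta^{\ell-\ell'-2\delta|I|}\ge1$. Having done so, we drop the constraints on the class sizes, and the sum factors over the rows.

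Let $i\notin I$, and suppose that $a$ vertices of $V_i$ do not get color $i$. Then $a\le(1/3+o(1))s$, and $e^{-\lambda_1s_i}=O(k^{-2})$. So the factor of this row is at most
\[
\sum_a\binom{s_i}a\left(\frac k\beta\right)^ae^{-\lambda_1a(s_i-a)}\le\sum_a\frac{\left(O(s/k)e^{\lambda a}\right)^a}{a!}.
\]
The terms with $a\le1/\lambda$ sum to at most $e^{O(s/k)}$. For $a>1/\lambda$ we have $s/a=O(\ln n)$ and $e^{\lambda a}\le k^{0.7}$, so the term is at most $k^{-a/10}$, and these terms sum to at most $1/k$. Thus the rows outside $I$ contribute $e^{O(s)}$ altogether.

Let $i\in I$. Colors in $I$ have weight $1$ and the others have weight $\beta$, so the total weight is at most $2\beta k$. A cell of size $r$ contributes at most $e^{\lambda r/2}$ per vertex. This is at most $2$ if $r\le1/\lambda$, and at most $k^{0.7}$ in any case. At most $3\ln k$ cells of the row have size above $1/\lambda$, and their colors can be chosen in $e^{O(\ln^2k)}=e^{O(s)}$ ways. Also $e^{-\lambda_1\binom{s_i}2}\le(e^2/k)^{s_i}$. So the factor of this row is at most
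\[
\beta^{-2\delta}e^{O(s)}(e^2/k)^{s_i}\left(4\beta k+3k^{0.7}\ln k\right)^{s_i}\le e^{O(s)}(5e^2\beta)^{s_i},
\]
where the implicit constant does not depend on $\beta$. For small $\beta$ this is at most $e^{-s}$. Summing over $I$ costs a factor of at most $(1+e^{-s})^k=1+o(1)$.
\end{proof}

For far $\tau$ we need a precise bound on $R$. Let $\hat x_v$ and $\hat y_v$ be the centered degrees in $X$ and $Y$, and put
\[
L=\frac\theta n\sum_v\hat x_v\hat y_v,\qquad z=\max_{i,j}\left|r_{ij}-\frac{s_is_j}n\right|.
\]
Note that $|L|\le4\theta\delta^2=O(\ln n)$.

\begin{lem}\label{l:R}
There is $\xi=\lambda+\tO(1/n)$, not depending on $\tau$, such that
\[
\ln R\le\xi W-(e^\xi-1)w-L+\tO(z^2/n)+o(1).
\]
\end{lem}
\begin{proof}
The graph $X\cup Y$ has $2A-W$ edges, and its degrees differ by $O(\delta+z)$. Let $g_v\ge0$ be the degree of $v$ in $X\cap Y$, so that $\sum_vg_v=2W$. Since $\sum_v(\hat x_v+\hat y_v)=0$,
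\[
Q(X\cup Y)\ge\sum_v(\hat x_v+\hat y_v)^2-2\sum_v(\hat x_v+\hat y_v)g_v\ge2Q(X)+2\sum_v\hat x_v\hat y_v-16\delta W .
\]
Lemma \ref{l:avoid} now gives
\[
\ln R\le\phi(2A-W)-2\phi(A)-L+8\theta\delta W/n+\tO(z^2/n)+o(1).
\]
By concavity, $\phi(2A-W)\le\phi(2A-w)-\phi'(2A-w)(W-w)$. Using $w=A^2/N$,
\[
\phi(2A-w)-2\phi(A)=\sum_{i<m}\ln\left(1-\frac{wi}{(N-i-A)^2}\right)\le-w\sum_{i<m}\frac i{(N-i)^2}=-w(e^\lambda-1-\lambda)+o(1).
\]
Take $\xi=-\phi'(2A-w)+8\theta\delta/n$. It remains to note that $\theta\delta w/n=\tO(\delta/k)=o(1)$, and that replacing $\lambda$ by $\xi$ changes $w(e^\lambda-1-\lambda)$ by $\tO(s/n)=o(1)$.
\end{proof}

Put $b=\lceil s/\ln^{3/2}n\rceil$, so that $b\to\infty$ and $\lambda b\to0$, and define
\[
W_b=\sum_{i,j}\binom{\min(r_{ij},b)}2 .
\]
Exchanging the colors of two vertices changes $W_b$ by at most $2b$. Let $\mathcal E$ be an event that prescribes the colors of $\ell$ given vertices. We can enforce $\mathcal E$ one vertex at a time: if the vertex has the wrong color, exchange it with a random vertex of the right color that has not yet been treated. This produces the conditional distribution of $\tau$ after at most $\ell$ exchanges. Hence, for all $\xi\ge0$,
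\begin{equation}\label{e:cond}
\E[e^{\xi W_b}\mathbf 1_{\mathcal E}]\le e^{2\xi b\ell}\Pr[\mathcal E]\,\E e^{\xi W_b}.
\end{equation}

The next lemma says that $W_b$ has at most the exponential moments of a Poisson variable with mean $w$. Its proof uses the Fortuin--Kasteleyn expansion \cite{FK}.

\begin{lem}\label{l:mgf}
For $0\le\xi\le3\lambda$ we have $\E e^{\xi W_b}\le(1+o(1))\exp((e^\xi-1)w)$.
\end{lem}
\begin{proof}
Put $\vartheta=e^\xi-1$. Let $Y_b\subseteq X\cap Y$ consist of a clique on the $\min(r_{ij},b)$ smallest vertices of each cell. Sample $\tau$ with probability proportional to $e^{\xi W_b}$, and form $F\subseteq Y_b$ by keeping each edge independently with probability $1-e^{-\xi}\le\vartheta$. A graph $F\subseteq X$ then appears with probability
\begin{equation}\label{e:FK}
\vartheta^{|F|}\Pr[F\subseteq Y_b]\big/\E e^{\xi W_b},
\end{equation}
where $\Pr$ and $\E$ still refer to uniform $\tau$.

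By \eqref{e:cond}, a given connected graph $T\subseteq X$ on $c$ vertices lies in $F$ with probability at most $\vartheta^{|T|}k(2/k)^c$. For bounded $c$, the expected number of $c$-vertex trees in $F$ is therefore $O(n(\ln n/k)^{c-1})$, and the expected number of $c$-cycles is $\tO(k^{2-c})$. So w.h.p.\ $F$ is \emph{good}, in the following sense: it is a forest with at most $J=\lceil s\ln^2n\rceil$ edges, its components have at most $\lceil2/\eps\rceil$ vertices, and at most $(s/k)\ln^3n$ of them have three or more vertices. We claim that, uniformly over good $F$,
\begin{equation}\label{e:forest}
\Pr[F\subseteq Y]\le(1+o(1))\alpha^{|F|}.
\end{equation}
Summing \eqref{e:FK} over good $F$ then gives $\E e^{\xi W_b}\le(1+o(1))(1+\vartheta\alpha)^A\le(1+o(1))e^{\vartheta w}$, as required.

To prove \eqref{e:forest}, color the non-trivial components of $F$ one at a time. Let $f_j$ be the current number of unused places of color $j$. Put $n'=\sum_jf_j=n(1-\tO(1/k))$, $\bar f=n'/k$ and $V=\sum_j(f_j-\bar f)^2$. Initially $V=V_0\le k\delta^2=O(n)$. If the next component has $c$ vertices, it is monochromatic with probability $g=\sum_j(f_j)_c/(n')_c$. Consider the process that gives it color $j$ with probability proportional to $(f_j)_c$. Then $\Pr[F\subseteq Y]$ is the expectation, in this process, of the product of the successive values of $g$.

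For $c=2$ we have
\[
kg=1-\frac{k-1}{n'-1}+\frac{kV}{n'(n'-1)},
\]
and the initial value of this expression is $k\alpha\ge1-1/s$. For $c\ge3$, Taylor expansion and $0\le f_j\le2\bar f$ give $g\le k^{1-c}(1+O(1/n+kV/n^2))$. In both cases,
\[
g\le\alpha^{c-1}\exp\left(O\left(k(V-V_0)_+/n^2\right)+\tO(1/n)+O(1/s)\mathbf 1_{c\ge3}\right).
\]
Summed over all components, the last two terms give $\tO(1/k)$. Let $V_i$ be the value of $V$ after $i$ steps. By convexity, it suffices to show that
\begin{equation}\label{e:V}
\max_i\E\exp(\eta(V_i-V_0)_+)=1+o(1)\qquad\text{for }\eta=O(kJ/n^2)=\tO(1/n).
\end{equation}

A step that chooses color $j$ changes $V$ by $-2c(f_j-\bar f)+c^2(1-1/k)=O(s)$. The probability of choosing $j$ is $O(1/k)$ and is non-decreasing in $f_j$. So this change has conditional mean at most $c^2$ and conditional second moment $O(1+V/k)$. Hence, for $0\le\zeta\le2\sqrt k/n$,
\[
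\E[e^{\zeta V_{i+1}}\mid\text{first $i$ steps}]\le\exp\left((\zeta+O(\zeta^2/k))V_i+O(\zeta)\right).
\]
Start with $\zeta=\sqrt k/n$ and iterate at most $J$ times. The parameter grows by only $O(J/n^2)=o(\zeta)$, and we get
\[
\E e^{\zeta(V_i-V_0)}\le\exp\left(O(JV_0/n^2+\zeta J)\right)=1+o(1).
\]
Thus $\E e^{\zeta(V_i-V_0)_+}\le3$. By Jensen's inequality, the left side of \eqref{e:V} is at most $3^{\eta/\zeta}=1+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:second}]
If $C_0$ is large, close $\tau$ contribute $o(1)$ to $\E R$ by Lemma \ref{l:close}. Take $\xi$ from Lemma \ref{l:R}, and put $R_0=\exp(\xi W_b-(e^\xi-1)w)$. Lemma \ref{l:mgf}, applied at $\xi$ and at $2\xi$, gives
\[
\E R_0\le1+o(1),\qquad\E R_0^2\le(1+o(1))\exp((e^\xi-1)^2w)=e^{O(\ln^2n)}.
\]

\emph{Case 1: all cells have size at most $b$.} Here $W=W_b$. Let $\mathcal B$ be the event that $|L|>1/\ln n$ or $z>\sqrt s\ln^3n$. Outside $\mathcal B$ we have $R\le(1+o(1))R_0$, which contributes at most $1+o(1)$.

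The variable $L$ has mean zero and changes by $O(\ln n/n)$ under a transposition. So $\Pr[|L|>1/\ln n]\le e^{-\Omega(n/\ln^4n)}$ by Azuma's inequality. The Chernoff bound gives $\Pr[z\ge u]\le2k^2e^{-\Omega(\min(u^2k/s,\,u))}$, and for $u\le2s$ we have $\tO(u^2/n)=o(\min(u^2k/s,u))$. Since $|L|=O(\ln n)$ and $z\le2s$, it follows that
\[
\E\left[e^{2|L|+\tO(z^2/n)}\mathbf 1_{\mathcal B}\right]\le e^{-\Omega(\ln^3n)}.
\]
By the Cauchy--Schwarz inequality, $\mathcal B$ contributes $o(1)$.

\emph{Case 2: $\tau$ is far and some cell has size above $b$.} List the cells of size above $b$ as triples $(i,j,r)$. Call a listed cell \emph{medium} if it is not large. Now $z$ is at most the largest listed $r$, so Lemma \ref{l:R} gives $R\le n^{O(1)}R_0\prod e^{\lambda r^2/2+o(r)}$, with the product over the list. Let $\ell$ be the total size of the listed cells. Summing over their possible vertex sets and using \eqref{e:cond}, we see that a given list contributes at most $n^{O(1)}$ times
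\begin{equation}\label{e:list}
\frac1{(n)_\ell}\prod_{(i,j,r)}\binom{s_i}r(s_j)_r\,e^{\lambda r^2/2+o(r)}.
\end{equation}
Let $\ell_1=xn$ be the total size of the large cells. As $\tau$ is far, $x\le1-\beta/2$. Hence
\[
(n)_\ell\ge n^{\ell_1}e^{-\ell_1\psi(x)}\left(\frac{\beta n}{2e}\right)^{\ell-\ell_1},\qquad\psi(x)=\frac1x\int_0^x\ln\frac1{1-u}\,du .
\]
The function $\psi$ increases strictly from $\psi(0)=0$ to $\psi(1)=1$.

For a medium cell, $s/r=\tO(1)$ and $e^{\lambda r/2}=O(k^{2/3})$. Its factor in \eqref{e:list}, divided by $(\beta n/(2e))^r$, is therefore at most $k^{-r/4}$.

For a large cell put $\kappa_i=\lambda|s_i-s|/2\le1-\gamma/2$. We have $r!/n^r\le(ek)^{-r}e^{o(r)}$ and $\lambda r/2\le\ln k+\kappa_i-\lambda(s_i-r)/2+o(1)$. So its factor, divided by $n^r$, is at most
\[
\binom{s_i}r\binom{s_j}r\exp\left(r\left(-1+\kappa_i-\frac{\lambda(s_i-r)}2+o(1)\right)\right)\le e^{r(-1+\kappa_i+o(1))}.
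\]
Indeed, if $s_i-r\le s/\sqrt{\ln n}$, the binomial coefficients are $e^{o(r)}$. Otherwise they are $e^{O(r)}$ while $\lambda(s_i-r)\to\infty$. Together, then, the large cells contribute at most
\[
\exp\left(\ell_1(-1+\psi(x)+o(1))+\sum_{\rm large}r\kappa_i\right).
\]
If $\psi(x)\le\gamma/4$, the exponent is at most $-(\gamma/4-o(1))\ell_1$. Otherwise $\ell_1=\Omega(n)$. The large cells lie in distinct rows, so admissibility gives $\sum r\kappa_i=o(n)$, and the exponent is at most $-(1-\psi(1-\beta/2)-o(1))\ell_1$. In both cases it is at most $-\gamma'\ell_1$ for a constant $\gamma'>0$.

Thus \eqref{e:list} is at most $\prod_{\rm medium}k^{-r/4}\prod_{\rm large}e^{-\gamma'r}$. Its sum over all non-empty lists is at most
\[
\exp\left(k^2\sum_{r>b}k^{-r/4}+k^2\sum_{r>2s/3}e^{-\gamma'r}\right)-1=n^{-\omega(1)},
\]
because $b\to\infty$ and $s=\Omega(\ln^2n)$. So Case 2 contributes $o(1)$, and $\E R\le1+o(1)$.
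\end{proof}

\subsection{Completing the proofs}
\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:loc}]
Suppose that $d\ge n^\eps$, and put $s=n/t$. Since $E_{t-1}<e^{-s}$, Corollary \ref{c:first} shows that w.h.p.\ $\chi(\Gnd)\ge t$. Since $\Phi(t)\ge\ln E_t\ge-s$, inequality \eqref{e:jump} gives $\Phi(t+1)\ge(1-o(1))s\ln t$. Lemma \ref{l:profile}(a) and Proposition \ref{p:second} now show that w.h.p.\ $\chi(\Gnd)\le t+1$. If $E_t\ge e^{Cs}$ with $C$ large, they apply already to $k=t$. This proves Theorem \ref{t:loc}.

For Theorem \ref{t:main} we may assume that $\eps\le1/6$. Use Theorem \ref{t:loc} for $d\ge n^\eps$ and Theorem \ref{t:BK} for smaller $d$.
\end{proof}

\begin{proof}[Proof of the first half of Theorem \ref{t:gnp}]
By \cite{AK} we may assume that $p\ge n^{-2/3}$. Corollary \ref{c:first} and Proposition \ref{p:second} hold for $\Gnm$, with $d=2m/n$ not necessarily an integer. The proofs are the same, with the identity $\rho(X)=e^{\phi(|X|)}$ in place of Lemmas \ref{l:edge} and \ref{l:avoid}, and with $L=0$.

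Define $t$, and choose an admissible vector for $t+1$ colors, using $m=\lfloor pN\rfloor$. W.h.p.\ $\Gnp$ has $m+o(n)$ edges. Changing $m$ by $o(n)$ preserves admissibility. It changes $\phi(A)$ by only $o(s)$ for every coloring whose classes have size $O(s)$. Both estimates in the preceding proof tolerate this error, so w.h.p.\ $\chi(\Gnp)\in\{t,t+1\}$.
\end{proof}

\section{Proof of Theorem \ref{t:sharp}}\label{s:sharp}
Fix $c>2$, and put $K=c+1$ and $\gamma=(1-2/c)/2$. Let $q$ be a large integer. For multiples $n$ of $2q$ in $[e^{cq},3e^{cq}]$, put $d=n/q$ and $G_n=\Gnd$. Then $d=(c+o(1))n/\ln n$ as $q\to\infty$. We show that one of these pairs $(n,d)$ has the property in Theorem \ref{t:sharp}.

In this section we define $\Psi$, $\nu$ and $\mu_u$ using the fixed value $\lambda=-\ln(1-1/q)$, which is within $O(1/n)$ of the earlier one. By Lemma \ref{l:sizes}(c), $A(\sigma)=\tO(n)$ with $\nu$-probability $1-o(1)$. So $\Phi(k)=\Psi(n,k)+\tO(1)$ for critical $k$.

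Let $n_*$ be the least of our values of $n$, and let $a$ be least with $\mu_a(n_*)<1$. Then $\lambda a=(2+o(1))\ln n_*$ and $\mu_a(n_*)\ge n_*^{-1-o(1)}$. Doubling $n$ multiplies $\mu_a(n)$ by at least $2^a$, while adding $2q$ to $n$ multiplies it by $1+o(1)$. So some multiple $n_0\le2n_*$ of $2q$ has $\mu_a(n_0)=(1+o(1))n_0^\gamma$. From now on $n=(1+n_0^{-\Omega(1)})n_0$, so that $\mu_a(n)=(1+o(1))n^\gamma$.

\subsection{Adding independent sets}
\begin{lem}\label{l:slope}
For critical $k$,
\[
\Psi(n+a,k+1)\le\Psi(n,k)-(\gamma-o(1))\ln n,\qquad\Psi(n,k+1)\le\Psi(n,k)+O(\ln^3n).
\]
\end{lem}
\begin{proof}
Stirling's formula gives $\lambda a/2=\ln(n/a)+1+o(1)$, while $\lambda s/2=\ln(n/s)+o(1)$. Hence $a-s=(2+o(1))/\lambda$.

Consider $\nu_{n+a,k+1}$. By Markov's inequality the largest $\pi_u$ is $\Omega(1/s)$, and by Lemma \ref{l:sizes}(c) it is attained at $u=s+O(1)$. From there up to $a$, Lemma \ref{l:sizes}(b) gives $\pi_{u+1}/\pi_u\ge\exp(-\lambda(u-s)-o(1))$. Therefore
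\[
\pi_a\ge\exp\left(-(2+o(1))/\lambda\right)=n^{-2/c-o(1)},
\]
so $(k+1)\pi_a\ge n^{2\gamma-o(1)}$. Lemma \ref{l:sizes}(a) now gives the first inequality.

Next consider $\nu_{n,k+1}$. For $u\le2s$ we have $\pi_{u+1}/\pi_u\le\E_\nu[s_2e^{\lambda s_2}\mid s_1=u]\le n^{O(1)}$, by Lemma \ref{l:sizes}(c) applied to $\nu_{n-u,k}$. Hence $\pi_0\ge n^{-O(s)}$, and Lemma \ref{l:sizes}(a) gives the second inequality.
\end{proof}

Fix a multiple $j=(1+o(1))\ln^{16}n_0$ of $2q$, and put $n'=n+ja$. Partition $B=[n']\setminus[n]$ into $j$ sets of size $a$. Let $G'$ be $G_{n'}$ conditioned on these sets being independent.

\begin{lem}\label{l:plant}
The distributions of $\chi(G')$ and $\chi(G_{n'})$ have total variation distance $o(1)$.
\end{lem}
\begin{proof}
Let $Z$ count the ordered $j$-tuples of disjoint independent $a$-sets in $G_{n'}$. After a random relabeling of its vertices, $G'$ has density $Z/\E Z$ with respect to $G_{n'}$. So it suffices to show that $\E Z^2\le(1+o(1))(\E Z)^2$.

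By Lemma \ref{l:edge}, $\rho(X)=(1+o(1))e^{-\lambda|X|}$ whenever $|X|=\tO(1)$. Hence $\E Z^2/(\E Z)^2=(1+o(1))\E e^{\lambda W}$, where $W$ counts the pairs that lie inside a set of each of two random tuples. Summing over the possible intersections of size at least two,
\[
\E e^{\lambda W}\le\exp\left(j^2\sum_{r=2}^aT_r\right),\qquad T_r=\binom ar\frac{(a)_r}{n^r}e^{\lambda\binom r2}.
\]
For $r\le2a/3$ we have $T_r\le(a^2e^{\lambda a/3}/n)^r\le n^{-r/4}$. For larger $r<a$ we have $T_{r+1}/T_r=(a-r)^2e^{\lambda r}/((r+1)n)>1$. Finally, $T_a\le1/\mu_a(n)$. So $\E e^{\lambda W}\le1+o(1)$.
\end{proof}

\subsection{Restoring regularity}
The graph $G'[[n]]$ is only nearly regular. The next lemma compares it with $G_n$. Let $G_\bd$ be the uniformly random graph on $[n]$ with degree sequence $\bd$.

\begin{lem}\label{l:couple}
Suppose that $\bd$ has even sum $dn+\tO(1)$ and that $d_v=d+\tO(1)$ for all $v$. Then, for all $k$ and $h\ge1$,
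\[
\Pr[\chi(G_\bd)\le k+h]\ge\Pr[\chi(G_n)\le k]-O\left(\frac{\ln^3n}{hn}\sum_v|d_v-d|\right)-o(1).
\]
\end{lem}
\begin{proof}
For any sequence $\bd$ with even sum and entries $d+\tO(1)$, the graph $G=G_\bd$ has the following two properties with probability $1-O(n^{-10})$. We call such a graph \emph{typical}.

(i) Every vertex set $U$ spans $p\binom{|U|}2+\tO(n^{3/2})$ edges. Indeed, by Theorem \ref{t:MW}, the binomial random graph of the same density has degree sequence $\bd$ with probability $e^{-\tO(n)}$. So the Chernoff bound and a union bound over $U$ apply.

(ii) For all $x\ne y$, $|\Gamma_G(x)\setminus\Gamma_G[y]|=d(1-p)+\tO(\sqrt n)$. To see this, condition on whether $xy$ is an edge. The probability of a given pair of neighborhoods for $x$ and $y$ is proportional to the number of graphs on the other vertices with the remaining degrees. We have $\binom{n-3}{d_v-i}/\binom{n-3}{d_v}=\theta^i(1+\tO(1/n))$ for $i\le2$. So by Theorem \ref{t:MW} this number varies only by a factor $e^{\tO(1)}$ over all pairs of neighborhoods. Now apply the Chernoff bound for the hypergeometric distribution.

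We change degree sequences by two kinds of random moves. A move fails if the current graph is not typical.

A \emph{transfer} takes $\bd$ to $\bd-\be_x+\be_y$. It replaces $xv$ by $yv$, for a uniformly random $v\in\Gamma_G(x)\setminus\Gamma_G[y]$. Consider a possible result $H$, and put $i=|\Gamma_H(y)\setminus\Gamma_H[x]|$. It has $i$ preimages, each of which offers $i+d_x-d_y-1$ choices. Apart from failures, it therefore receives probability proportional to $i/(i+d_x-d_y-1)$. By (ii), this is constant over typical $H$ up to a factor $1+\tO(n^{-3/2})$. So a transfer takes the uniform distribution to within total variation distance $\tO(n^{-3/2})$ of the uniform distribution.

A \emph{shortcut} takes $\bd$ to $\bd-2\be_x$. It replaces $xu,xv$ by $uv$, for a uniformly random non-adjacent pair $u,v\in\Gamma_G(x)$. The reverse move replaces a uniformly random edge $uv$ outside $\Gamma_G[x]$ by $xu,xv$. By (i), in either direction the number of choices is constant over typical graphs up to a factor $1+\tO(n^{-1/2})$. So either move preserves uniformity up to an error $\tO(n^{-1/2})$.

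Starting from $G_n$, correct the degree sum by $\tO(1)$ shortcuts or reverse moves. Then reach $\bd$ by at most $\sum_v|d_v-d|+\tO(1)=\tO(n)$ transfers. The errors add up to $o(1)$.

Fix an optimal coloring of the initial graph. By Corollary \ref{c:first}, w.h.p.\ its classes have size at most $\Delta=O(\ln^2n)$. Each move then creates a monochromatic edge with probability $O(\Delta/d)=O(\ln^3n/n)$. Each such edge can be repaired with one new color, and Markov's inequality completes the proof.
\end{proof}

\begin{cor}\label{c:step}
With $h=\lceil\ln^{13}n_0\rceil$, uniformly in $k$,
\[
\Pr[\chi(G_{n'})\le k+j+h]\ge\Pr[\chi(G_n)\le k]-o(1).
\]
\end{cor}
\begin{proof}
Given its degree sequence $\bd$, the graph $G'[[n]]$ is distributed as $G_\bd$. We have $d_v=d+ja/q-|\Gamma_{G'}(v)\cap B|$ and
\[
\sum_vd_v=\frac{(n-ja)(n+ja)}q+2|G'[B]|=dn+\tO(1).
\]
By Lemma \ref{l:edge}, one or two given pairs between $v$ and $B$ are absent from $G'$ with probability $1-1/q+\tO(1/n)$ or $(1-1/q)^2+\tO(1/n)$, respectively. Hence $\E(d_v-d)^2=O(ja)$, and $\E\sum_v|d_v-d|=O(n\ln^9n)$. Now apply Lemma \ref{l:couple}, color $B$ with $j$ new colors, and apply Lemma \ref{l:plant}.
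\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Suppose that, for each of our values of $n$, some interval of length $\ln n$ contains $\chi(G_n)$ with probability at least $2/3$. Put $I=\lceil n_0^{1-1/(4K)}\rceil$, and let $k_0\ge2$ be least with $\Psi(n_0,k_0)\ge2I$. By the discussion following \eqref{e:crude}, $k_0$ is critical. By Lemma \ref{l:slope}, $\Psi(n_0,k_0)\le3I$. By Lemma \ref{l:profile}(b) and Proposition \ref{p:second}, w.h.p.\ $\chi(G_{n_0})\le k_0$.

For $i\le I$ put $n_i=n_0+ija$ and $k_i=k_0+i(j+2h)$. Both sequences change only by a factor $1+n_0^{-\Omega(1)}$, so $k_i$ is critical for $n_i$ and the preceding results apply uniformly.

We claim that $\Pr[\chi(G_{n_i})\le k_i]\ge2/3$ for all $i\le I$. If this holds for $i$, then Corollary \ref{c:step} gives $\chi(G_{n_{i+1}})\le k_i+j+h$ with probability greater than $1/3$. The interval assumed for $n_{i+1}$ must therefore start at or below $k_i+j+h$. So it ends below $k_{i+1}$, which proves the claim.

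On the other hand, Lemma \ref{l:slope} gives
\[
\Psi(n_{i+1},k_{i+1})-\Psi(n_i,k_i)\le-(\gamma-o(1))j\ln n_0+O(h\ln^3n_0)\le-4 .
\]
Hence $\Psi(n_I,k_I)\le-I$. By Corollary \ref{c:first}, w.h.p.\ $\chi(G_{n_I})>k_I$, contradicting the claim.
\end{proof}

The second half of Theorem \ref{t:gnp} follows from the same argument with $G_n=\mathcal G(n,1/q)$. Proposition \ref{p:second} applies after conditioning on the number of edges, as in Section \ref{s:main}, and the first moment is exactly $e^{\Psi(n,k)}$. Lemma \ref{l:couple} is not needed, since $G'[[n]]$ now has the distribution of $G_n$.

\section{Concluding remarks and open problems}
We have shown that two-point concentration of $\chi(\Gnd)$ holds up to $d=(2-\eps)n/\ln n$, and that the constant $2$ cannot be increased. We close with two consequences and with what remains open.
\begin{itemize}
\item For most degrees the chromatic number takes a single value, which addresses another question of \cite{BK}. Increasing $m$ by one multiplies $E_k$ by at most $1-A_0/N\le1-1/(2k)$. So for each $k$, only $O(1)$ values of $d$ satisfy $e^{-n/k}\le E_k<e^{Cn/k}$. Thus for $D\le(2-\eps)n/\ln n$, the last statement of Theorem \ref{t:loc} applies to all but $O(D/\ln n)$ of the degrees in $[n^\eps,D]$.
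\item For $n^\eps\le d=o(\sqrt n)$ and critical $k$, formula \eqref{e:crude} becomes $\ln E_k=n\ln k+m\ln(1-1/k)+o(n/k)$. Hence w.h.p.\ $\chi(\Gnd)=k$ whenever
\[
(2k-3)\ln(k-1)+3\le d\le(2k-1)\ln k-C',
\]
for a suitable $C'=C'(\eps)$. This matches the picture for large constant $d$ in \cite{CEH}. Our proof does not locate the two values when $d\to\infty$ and $d=n^{o(1)}$.
\item Like the results of \cite{Hec21,HR}, Theorem \ref{t:sharp} gives non-concentration only along some sequence. It would be interesting to find the width of the distribution for every pair $(n,d)$ above the threshold, and to describe the transition in the window $d=(2+o(1))n/\ln n$.
\end{itemize}

\end{document}
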